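\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\hbar}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\be}{\mathbf e}
\newcommand{\av}{\mathrm{ave}}
\newcommand{\tV}{\widetilde V}
\newcommand{\tF}{\widetilde F}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\begin{document}
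\openup1pt

\title[Spectral determination without symmetry]{Spectral determination without symmetry for perturbations of the harmonic oscillator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inverse spectral problem for the operator $S_0+\h^2V$, where $S_0$ is the semiclassical harmonic oscillator on $\bbR^n$. We prove, in every dimension and with no symmetry assumption, that the low-lying eigenvalues determine the Taylor series of $V$ up to an orthogonal transformation, provided one polynomial in finitely many Taylor coefficients does not vanish. In particular generic analytic potentials are spectrally determined. Among potentials with nonresonant Hessian the possible exceptions have infinite codimension. The method also shows that a generic analytic potential well in $\bbR^n$ is determined by the bottom of the spectrum of $-\frac{\h^2}2\Delta+V$.
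\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let
\[
S_0=\frac12\Bigl(-\h^2\Delta_{\bbR^n}+|x|^2-n\h\Bigr)
\]
be the harmonic oscillator, normalized so that its eigenvalues are $0,\h,2\h,\dots$. We will be concerned with the operators
\begin{equation}\label{SV}
S_V=S_0+\h^2V,
\end{equation}
where $V$ is \emph{admissible}: real, smooth, and bounded below by $-C(1+|x|^2)$ for some $C$. For small $\h$ the spectrum of $S_V$ is a sequence $\lambda_0\le\lambda_1\le\cdots$, in which each multiple eigenvalue of $S_0$ has split into a cluster. We call $V$ and $\tV$ \emph{isospectral} if
\[
\lambda_j(\h;V)-\lambda_j(\h;\tV)=O(\h^\infty)\qquad\text{for each fixed } j.
\]
These data do not see a change of $V$ on a compact set away from the origin, nor an orthogonal change of variables. The most one can hope for is therefore that $V$ be \emph{spectrally determined at the origin}, in the sense that every admissible $\tV$ isospectral to $V$ has the same Taylor series at $0$ as $V\circ O$, for some $O\in O(n)$. When both potentials are real analytic this gives $\tV=V\circ O$.

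Guillemin, Uribe and Wang \cite{GUW1} computed the first band invariants of (\ref{SV}). They deduced that for $n=2$ an analytic potential which is even in each variable, and whose Hessian at $0$ has distinct eigenvalues, is determined among such potentials. In \cite{GUW2} they used the heat trace to detect special classes of potentials, such as the radial ones, and in \cite{GUW3} they constructed a spectrally determined normal form in two dimensions.

In this paper we remove both the symmetry and the restriction on the dimension. We will show that \emph{for every $n$ there is a nonzero polynomial in finitely many Taylor coefficients such that every admissible $V$ at which it does not vanish is spectrally determined at the origin}. Nothing beyond admissibility is assumed about $\tV$. We will show moreover that \emph{among potentials with nonresonant Hessian the possible exceptions have infinite codimension}. For $n=2$, nonresonance just means that the two eigenvalues of the Hessian are distinct. (See Theorem \ref{main} and Corollary \ref{cor}.)

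There is a parallel problem for the bottom of the spectrum of $-\frac{\h^2}2\Delta+V$. Colin de Verdi\`ere and Guillemin \cite{CG} solved it for $n=1$ when $V'''\neq0$ at the minimum. They asked whether their result holds in higher dimensions, and expected that it does not. For $n\geq 2$ the reconstruction theorems known to us require symmetry: all the coordinate reflections in \cite{GU}, a special form of $V$ in \cite{Hez}, and one reflection, with $n=2$, in the recent papers of K.~Wang \cite{Wa} (who prescribes further data) and Wei \cite{Wei} (who assumes a generic $10$-jet). In \S\ref{schr} we prove generic determination for this problem as well, for all $n$ and without symmetry.

The cited reconstructions recover the Taylor coefficients one after another. We will instead study the \emph{derivative} of the spectral invariants with respect to $V$, to all orders in $\h$. It is encoded in a generating function on which the Weyl algebra acts (\S\ref{var}). The Noetherian property of this algebra reduces the problem to a finite jet (\S\ref{rig}), and the linear relations satisfied by the derivative determine that jet (\S\ref{fiber}). The idea of comparing such relations at a generic point and at another point of the same fiber is borrowed from Connelly's work on bar frameworks \cite{Con}.

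The price of this approach is that the polynomial is not explicit, and we have no bound on the order of the jet it involves. We do not know whether \emph{every} analytic potential is spectrally determined. Also, symmetric potentials are not generic, so the earlier theorems are not special cases of ours (but see Remark \ref{sym}).

\section{The eigenvalue clusters}\label{clusters}

\subsection{The normal form}

We recall the quantum Birkhoff normal form (compare \cite{CVN}, \cite{GUW3}) in the version we need. Our symbols are formal power series in $x$, $p$ and $\eps=\h^2$, graded by
\[
\deg x_i=\deg p_i=1,\qquad \deg\eps=4.
\]
We write $f_d$ for the part of degree $d$ of a symbol $f$. The Weyl symbol of $\frac i\h[\hat f,\hat f']$ is
\begin{equation}\label{moyal}
(\ad f)f'=[f,f']=\sum_{j\ge0}\frac{(-\eps/4)^j}{(2j+1)!}\,f\Lambda^{2j+1}f',\qquad
\Lambda=\overleftarrow{\partial_p}\cdot\overrightarrow{\partial_x}-\overleftarrow{\partial_x}\cdot\overrightarrow{\partial_p}.
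\end{equation}
Thus $\ad f_d$ raises degrees by $d-2$, and $\ad f_2$ is the Poisson bracket $\{f_2,\cdot\}$. Let $I_i=\frac12(x_i^2+p_i^2)$ and $H=\sum I_i$. We denote by $f^{\av}$ the average of $f$ along the flow of $H$, and by $\langle f\rangle$ its average over the torus generated by $I_1,\dots,I_n$. Torus invariant symbols commute with each other.

After a rotation the Taylor series of $V$ is
\begin{equation}\label{taylor}
V=V(0)+\sum a_ix_i^2+\sum_{|\beta|\ne0,2}v_\beta x^\beta .
\end{equation}
The constant only shifts the spectrum, and we will drop it. A \emph{resonance} is a relation $a\cdot\nu=0$ with $0\ne\nu\in\bbZ^n$ and $\sum\nu_i=0$. Its \emph{order} is $\sum|\nu_i|$. The Hessian is \emph{nonresonant} if there are no resonances.

Let $Q=\sum a_iI_i$ and $z=x+ip$. The monomial $z^\mu\bar z^{\mu'}$ is an eigenvector of $\ad H$ and of $\ad Q$, with eigenvalues $-i(|\mu|-|\mu'|)$ and $-ia\cdot(\mu-\mu')$. Proceeding degree by degree, one therefore finds a unique $g$ with $g^{\av}=0$ such that
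\[
e^{\ad \eps g}(H+\eps V)=H+\eps B',\qquad \{H,B'\}=0 .
\]
Here $B'-Q$ begins in degree four. In the absence of resonances one next finds a unique $q$, beginning in degree four, with $\{H,q\}=0$ and $\langle q\rangle=0$, such that $B=e^{\ad q}B'$ is torus invariant. Altogether
\begin{equation}\label{nf}
\Theta(H+\eps V)=H+\eps B,\qquad \Theta=e^{\ad q}e^{\ad\eps g}.
\end{equation}
The following properties are immediate from the recursion.
\begin{enumerate}
\item[(N1)] $g_d$, $q_d$ and $B_d$ are polynomials in the $v_\beta$ with $|\beta|\le d$. Their coefficients are rational functions of $a$, regular where there is no resonance of order $\le d$. The construction commutes with the group $\Gamma=\{\pm1\}^n$ of sign changes of the coordinates.
\item[(N2)] $B_d-\langle V_d\rangle$ depends only on the $V_j$ with $j<d$.
\item[(N3)] Modulo $\eps$ one has $\{H,g\}=V-V^{\av}$ and $B'=V^{\av}$. Hence, modulo $\eps$, the symbols $q$ and $B$ depend only on the even part of $V$, and
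\[
\{Q,q_d\}=V_d^{\av}-\langle V_d\rangle+\text{terms depending only on }a,V_4,\dots,V_{d-2}.
\]
\end{enumerate}

\subsection{The eigenvalues}

Put $h=\sqrt\h$ and $x=hy$. A symbol of degree $d$ then quantizes to $h^d$ times a differential operator in $y$ with polynomial coefficients. These operators act on formal series in $h$ whose coefficients are finite combinations of the Hermite functions $\phi_\alpha$, $\alpha\in\bbN^n$. For torus invariant $f$ one has $\hat f\phi_\alpha=\sum_d h^df_d[\alpha]\phi_\alpha$, where $f_d[\alpha]$ is a polynomial in $\alpha$ of degree at most $d/2$ which determines $f_d$. We set
\[
E_\alpha=\h|\alpha|+\h^2\sum_d h^dB_d[\alpha].
\]

Suppose there is no resonance of order $\le D$, and define $\Theta_D$ by truncating $g$ and $q$ at degree $D$. Then $\Theta_D$ is conjugation by a formal unitary operator $U$, and the formal expansion $\hat S_V$ of $S_V$ satisfies
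\begin{equation}\label{diag}
U^{-1}\hat S_VU=\operatorname{diag}(E_\alpha)+O(h^{D+5}).
\end{equation}
For $D=3$ the truncation of $q$ is zero, and no hypothesis on $a$ is needed.

\begin{lemma}\label{quasi}
In this situation, for each $l$, the first $\binom{n+l}{n}$ eigenvalues of $S_V$ agree modulo $O(h^{D+5})$ with the $E_\alpha$, $|\alpha|\le l$, arranged in increasing order. Every formal eigenvalue of $\hat S_V$ is within $O(h^\infty)$ of the spectrum of $S_V$.
\end{lemma}

\begin{proof}
Since $V\ge -C(1+|x|^2)$, the min-max principle shows that for small $\h$ at most $\binom{n+l}n$ eigenvalues lie below $\h(l+\frac12)$. Truncating the series $U\phi_\alpha$, $|\alpha|\le l$, and multiplying by a cutoff in $x$, we obtain that many almost orthonormal quasimodes with errors $O(h^{D+5})$. The spectral theorem gives the first assertion. For the second, truncate a formal eigenvector in the same way.
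\end{proof}

\begin{lemma}\label{inv}
Let $V$ and $\tV$ be isospectral. Then $V(0)=\tV(0)$, and after an orthogonal change of variables in $\tV$ they have the same quadratic part. If in addition there is no resonance of order $\le 2K$, then $B_d=\widetilde B_d$ for $d\le K$.
\end{lemma}

\begin{proof}
By the case $D=3$, with the constant restored, the eigenvalues are
\[
\h|\alpha|+\h^2V(0)+\h^3\sum a_i(\alpha_i+\tfrac12)+O(\h^4).
\]
The first $n+1$ of them give $V(0)$ and the $a_i$. Under the additional hypothesis, the order of the $E_\alpha$ with $|\alpha|\le K$ is dictated by $a$. Hence $B_d[\alpha]=\widetilde B_d[\alpha]$ for $d\le K$ and $|\alpha|\le K$, and these values determine the polynomials.
\end{proof}

\subsection{Generic potentials}

For $d\ge2$ let $J^d$ be the real vector space with coordinates $a_i$ and $v_\beta$, $|\beta|\le d$. We write $j^dV\in J^d$ for the jet of (\ref{taylor}). From now until the end of \S\ref{results} we fix $k\ge 2$ and an irreducible real algebraic set $X\subset J^k$ which is not contained in any resonant hyperplane $a\cdot\nu=0$. The main examples are $X=J^2$ and a single jet with nonresonant Hessian. Let $X^d$ be the preimage of $X$ in $J^d$.

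\begin{definition}
A statement holds for \emph{generic $V$ over $X$} if there are $d\ge k$ and a polynomial $\Pi$, not identically zero on $X^d$, such that it holds for all admissible $V$ with $j^dV\in X^d$ and $\Pi(j^dV)\ne0$.
\end{definition}

By irreducibility we may impose finitely many generic conditions at once. The absence of resonances up to a given order is one of them.

\begin{lemma}\label{sep}
There is an integer $s$ such that, for generic $V$ over $X$, the series $E_\alpha$, $\alpha\in\bbN^n$, are pairwise distinct modulo $h^{s+1}$.
\end{lemma}

\begin{proof}
By (N2), the coefficient of $x_i^{2j}$ in $V$ enters $B_{2j}[\alpha]$ linearly, with factor $\mu_j(\alpha_i)$. Here $\mu_j$ is the polynomial with $\mu_j(t)=(y^{2j}\phi_t,\phi_t)$ for $t\in\bbN$, in one dimension. The matrix of $y$ in the Hermite basis has the entries $\sqrt{(t+1)/2}$ next to the diagonal and zeros elsewhere. Expanding its power as a sum over paths shows that $\mu_j$ is strictly increasing on $\bbN$.

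Let $j$ run over the $2n+1$ values $k+1,\dots,k+2n+1$, and let $d=2(k+2n+1)$. Let $Z\subset\bbR^{2n}$ be the set of pairs $(\alpha,\alpha')$ such that for each of these $j$ there is an $i$ with $\mu_j(\alpha_i)\ne\mu_j(\alpha_i')$. It contains all pairs of distinct points of $\bbN^n$. Fix a pair in $Z$, and a point of $X$ with no resonance of order $\le d$. The $2n+1$ equations
\[
B_{2j}[\alpha]=B_{2j}[\alpha']
\]
can be solved successively for $2n+1$ of the free coefficients of $V$. The jets which satisfy them for some pair in $Z$ therefore form a semialgebraic set of dimension less than $\dim X^d$, and such a set lies in a proper algebraic subset of $X^d$. Take $s=d+4$.
\end{proof}

It will be convenient to work over the field
\[
L=\bbR(X)(v_\beta:|\beta|>k),
\]
where $\bbR(X)$ is the field of rational functions on $X$. We call (\ref{taylor}), with its coefficients regarded as elements of $L$, the \emph{universal potential}. It has no resonances. An identity involving finitely many elements of $L$ specializes to generic $V$ over $X$. Note that a sum of squares of nonzero elements of $L$ is nonzero.

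\section{The first variation of the band invariants}\label{var}

\subsection{A generating function}

Introduce variables $T_1,\dots,T_n$ and the formal Gaussian average
\[
\calG f=\exp\Bigl(\tfrac12\sum T_i(\partial_{x_i}^2+\partial_{p_i}^2)\Bigr)f\,\Big|_{x=p=0}.
\]
One has $\calG f=\calG\langle f\rangle$ and $\calG I^\gamma=\gamma!\,T^\gamma$. So the normal form is equivalent to the power series
\[
\calE(V)=\calG B
\]
in $T$ and $\eps$. We refer to its coefficients as the band invariants at the origin. (The average $\calG$ plays the part that Mehler's kernel plays in \cite{GUW2}.)

\begin{proposition}\label{hf}
If $W$ is a variation of the coefficients $v_\beta$, then $d\calE_V(W)=\calG\Theta W$.
\end{proposition}

\begin{proof}
The variation of $\Theta$ has the form $(\ad f)\Theta$ for some symbol $f$. By (\ref{nf}),
\[
\eps\,\delta B=\eps\,\Theta W+[f,H+\eps B].
\]
The torus average of the bracket is $[\langle f\rangle,H+\eps B]=0$.
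\end{proof}

Our main object is the generating function of this derivative,
\[
F(\xi,T,\eps)=\calG\Theta e^{\xi\cdot x}=\sum_{m\ge0}\eps^mF_m(\xi,T),
\qquad \calG\Theta W=W(\partial_\xi)F\big|_{\xi=0}.
\]
Replacing $V$ by $V\circ\sigma$, $\sigma\in\Gamma$, preserves $\calE$ and replaces $F$ by $F(\sigma\xi)$.

We assign \emph{weights} by
\[
\wt T_i=2,\qquad\wt\xi_i=-1 .
\]
Derivatives get the opposite weights, and $\be=\exp(\frac12\sum T_i\xi_i^2)$ has weight zero. Let $\calP=L[\xi,T]\be$. Let $\widehat\calP$ be the space of formal sums of homogeneous elements of $\calP$ whose weights are bounded below. The weight of such a sum is the lowest weight that occurs, and its \emph{leading term} is the component of that weight.

If $f(x,p)$ is a homogeneous polynomial of degree $r$, then
\[
\calG(fe^{\xi\cdot x})=\be\,\calG\bigl[f(x_1+T_1\xi_1,\dots,x_n+T_n\xi_n,p)\bigr]
\]
lies in $\calP$ and is homogeneous of weight $r$. The part of $\Theta$ which raises degrees by a given amount $r$ is a differential operator with polynomial coefficients. It follows that
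\begin{equation}\label{degwt}
\text{this part contributes to $F_m$ exactly its component of weight $r-4m$.}
\end{equation}
In particular $F_m\in\widehat\calP$, and $F_0$ has leading term $\be$. By (N1),
\begin{equation}\label{far}
\wt\frac{\partial F_m}{\partial v_\beta}\ge|\beta|-2-4m .
\end{equation}

\subsection{The leading terms}

Call $\beta$ \emph{mixed} if at least one $\beta_i$ is odd. Mixed monomials are exactly those with $\langle x^\beta\rangle=0$.

\begin{proposition}\label{lead}
Give $\eps$ the weight $2$. Then $F=F^0+F^1+\cdots$, where $F^r$ is homogeneous of weight $r$ and has the parity of $r$ under $\xi\mapsto-\xi$. Moreover
\[
F^0=e^{\Phi},\qquad F^1=\eps u\,e^\Phi,
\]
with
\[
\Phi=\tfrac12\sum T_i\xi_i^2+\sum_{j\ge1}\eps^jc_j(T,\xi),\qquad
u=\sum_{j\ge0}\kappa_j\eps^jV_{2j+1}(\xi).
\]
The $\kappa_j$ are nonzero rational numbers. The $c_j$ are polynomials, linear in $T$, of the form
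\begin{equation}\label{cj}
c_j=\sum_{|\beta|=2j+2}v_\beta\,\ell_\beta(T)\,\xi^\beta+\text{terms depending only on }a,V_4,\dots,V_{2j}.
\end{equation}
The linear forms $\ell_\beta$ depend only on $a$, and $\ell_\beta\neq0$ if $\beta$ is mixed.
\end{proposition}

This holds for any potential without resonances over a field of characteristic zero. The computation is given in the appendix.

For $|\beta|=2j+1$ put $\ell_\beta=\kappa_j$. We will use two consequences of the proposition. The first is the crude bound
\begin{equation}\label{crude}
\wt F_m\ge-3m .
\end{equation}
The second is that for every mixed $\beta$ there is an $m\le(|\beta|+1)/2$ such that
\begin{equation}\label{near}
\frac{\partial F_m}{\partial v_\beta}\quad\text{has the leading term}\quad\ell_\beta\,\xi^\beta\be\ne0 .
\end{equation}
Indeed, take $m=j$ if $|\beta|=2j+2$, and $m=j+1$ if $|\beta|=2j+1$. Comparing (\ref{far}) with (\ref{near}), we see that $v_\beta$ enters any fixed $F_m$ at a weight near $|\beta|$ or higher, but enters a suitable later one at a weight near $-|\beta|$.

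\section{Spectral rigidity}\label{rig}

\subsection{The action of the Weyl algebra}

The Weyl algebra $\calD=L[T,\partial_T]$ is graded by weight, and is a left and right Noetherian domain \cite{MR}. Since $\partial_{T_i}\be=\frac12\xi_i^2\be$, the space $\calP$ is a free $\calD$-module with basis $\xi^\gamma\be$, $\gamma\in\{0,1\}^n$. For the universal potential let
\[
\calN=\sum_m\calD F_m\subset\widehat\calP .
\]

\begin{lemma}\label{cert}
If $\beta$ is mixed and $|\beta|$ is large enough, then $\ell_\beta\xi^\beta\be$ is the leading term of an element of $\calN$.
\end{lemma}

\begin{proof}
The leading terms of the elements of $\calN$ span a graded submodule of $\calP$. This submodule is generated by the leading terms of finitely many elements $R_i\in\calN$, each a finite $\calD$-linear combination of the $F_m$. Let $\partial=\partial/\partial v_\beta$, acting on coefficients. For large $|\beta|$ it annihilates the operators in these combinations. So by (\ref{far}) there is a constant $C$, independent of $\beta$, with
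\[
\wt\partial R_i\ge\wt R_i+|\beta|-C .
\]

Take $m$ as in (\ref{near}). Cancelling leading terms finitely many times, and using (\ref{crude}), we can write
\[
F_m=\sum A_iR_i+R,\qquad A_i\in\calD,\quad\wt A_i+\wt R_i\ge-3m,\quad \wt R\ge0 .
\]
Then
\[
\partial F_m-\sum(\partial A_i)R_i=\sum A_i\,\partial R_i+\partial R .
\]
The right side has weight at least $\min(0,|\beta|-C-3m)$, and $|\beta|-3m\ge-(|\beta|+3)/2$. The leading term of $\partial F_m$ has weight at most $2-|\beta|$, which is strictly smaller when $|\beta|$ is large. It is therefore also the leading term of $\sum(\partial A_i)R_i\in\calN$.
\end{proof}

\subsection{Reduction to a finite jet}

\begin{theorem}\label{rigid}
There is an integer $D$ such that the following holds for generic $V$ over $X$. If $\tV$ is isospectral to $V$ and $\tV-V=O(|x|^D)$ at the origin, then $\tV$ and $V$ have the same Taylor series.
\end{theorem}

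\begin{proof}
Choose $d_0\ge n$ so that Lemma \ref{cert} applies for $|\beta|\ge d_0$. Let $\mathcal B$ consist of $0$ and of the mixed $\beta$ with $|\beta|\in\{d_0,d_0+1\}$, and put $\ell_0=1$. For $\beta\in\mathcal B$ we have finite sums
\begin{equation}\label{id}
\sum_mA_{\beta m}F_m=\ell_\beta\xi^\beta\be+\text{terms of higher weight},\qquad A_{\beta m}\in\calD .
\end{equation}
Choose $K\ge d_0$ so large that, for all the operators which occur,
\begin{equation}\label{K}
\wt A_{\beta m}+K-4m>\wt(\ell_\beta\xi^\beta).
\end{equation}
Let $D=K+s+1$, with $s$ as in Lemma \ref{sep}. The operator $\Theta-\Theta_D$ raises degrees by at least $K$. So by (\ref{degwt}) and (\ref{K}), the identities (\ref{id}) remain true when $F$ is formed with $\Theta_D$ in place of $\Theta$. In this form they specialize to generic $V$ over $X$. We may also assume that the $\ell_\beta$, $\beta\in\mathcal B$, remain nonzero, that there is no resonance of order $\le D$, and that Lemma \ref{sep} applies.

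Suppose that the Taylor series $W$ of $\tV-V$ begins with $W_N\neq0$, where $N\ge D$. With the operator $U$ of (\ref{diag}), both $U^{-1}\hat S_VU$ and $U^{-1}\hat S_{\tV}U$ are equal to $\operatorname{diag}(E_{\alpha})+O(h^D)$. Fix $\alpha$. Inverting $\operatorname{diag}(E_{\alpha'}-E_\alpha)$ on the orthogonal complement of $\phi_\alpha$ costs at most a factor $h^{-s}$. As $D>s$, the eigenvalue equations can be solved by iteration. This gives formal eigenvectors $\psi$ of $\hat S_V$ and $\tilde\psi$ of $\hat S_{\tV}$, both of the form $U(\phi_\alpha+O(h^K))$, with eigenvalues $E_\alpha+O(h^D)$.

By Lemmas \ref{quasi} and \ref{sep}, these two eigenvalues are the expansions of $\lambda_j(\h;V)$ and $\lambda_j(\h;\tV)$ for one and the same $j$. They are therefore equal, so
\[
0=(\hat W\psi,\tilde\psi)=(U^{-1}\hat WU\phi_\alpha,\phi_\alpha)+O(h^{N+K}).
\]
Since $\alpha$ is arbitrary, $\langle\Theta_DW\rangle$ has no terms of degree less than $N+K$. Thus the coefficient of $\eps^m$ in $\calG\Theta_DW$ has weight at least $N+K-4m$.

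Now apply $W(\partial_\xi)|_{\xi=0}$ to (\ref{id}) and take the component of weight $N+\wt(\ell_\beta\xi^\beta)$. On the left it vanishes, by (\ref{K}). On the right it is $\ell_\beta\,\calG(\partial_x^\beta W_N)$. Hence $\calG(\partial_x^\beta W_N)=0$, which says that $W_N$ contains no monomial $x^{\beta+2\gamma}$ with $\beta\in\mathcal B$ and $\gamma\in\bbN^n$. But every monomial of degree $N\ge d_0$ has this form, a contradiction.
\end{proof}

\section{Recovering the universal potential}\label{fiber}

In this section $V$ is the universal potential and $\Omega$ is any field containing $L$. We let $\tV$ be a series of the form (\ref{taylor}) over $\Omega$, with the same $a$, and we assume that
\begin{equation}\label{same}
\calE(\tV)=\calE(V).
\end{equation}
Objects attached to $\tV$ carry a tilde, and scalars are extended to $\Omega$.

\subsection{Comparing the generating functions}

Let $\widehat\calD$ be the ring of formal sums of homogeneous elements of $\calD$ with weights bounded below. Let $\calA$ be formed in the same way from the differential operators in $\xi$ with coefficients in $\Omega[\xi_1^{\pm1},\dots,\xi_n^{\pm1}]$. We stress that the elements of $\calA$ involve neither $T$ nor $\eps$.

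Both rings are left and right Noetherian domains. Indeed the underlying graded rings are, and elements of an ideal whose leading terms generate all its leading terms generate the ideal, by successive approximation. Consequently both rings have skew fields of fractions \cite{MR}, and the usual theory of rank applies to modules over them.

\begin{lemma}\label{dep}
Any $2^n+1$ linear combinations, with constant coefficients, of the series $F(\sigma\xi)$ and $\tF(\sigma\xi)$, $\sigma\in\Gamma$, are linearly dependent over $\calA$.
\end{lemma}

\begin{proof}
We first show that for finite sums with $A_m\in\widehat\calD$,
\begin{equation}\label{transfer}
\sum A_m\tF_m=0\quad\Longrightarrow\quad\sum A_mF_m=0 .
\end{equation}
Let $|\beta|>k$. As the characteristic is zero, $\partial/\partial v_\beta$ extends from $L$ to a derivation $\partial$ of $\Omega$, and $\partial a=0$. Applying $\partial$ to (\ref{same}) and using Proposition \ref{hf}, we get
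\[
\partial_\xi^\beta F\big|_{\xi=0}=W(\partial_\xi)\tF\big|_{\xi=0},\qquad W=\partial\tV .
\]
So if $\sum A_m\tF_m=0$, then $\sum A_mF_m$ contains no $\xi^\beta$ with $|\beta|>k$. Each of its homogeneous components is a polynomial times $\be$, and such a product has bounded degree in $\xi$ only if it is zero. This proves (\ref{transfer}).

Now write
\[
F_m=\sum_{\gamma\in\{0,1\}^n}\xi^\gamma F_{m\gamma}\be,\qquad F_{m\gamma}\in\widehat\calD,
\]
and likewise for $\tF_m$. Consider the matrix $(\tF_{m\gamma}\,|\,F_{m\gamma})$, with rows indexed by $m$ and with $2\cdot2^n$ columns. Any $2^n+1$ rows of its left half are left dependent, and by (\ref{transfer}) so are the full rows. Over a skew field the left row rank equals the right column rank. Clearing denominators, we find that any $2^n+1$ columns are right dependent over $\widehat\calD$.

The rules $T_i^*=\xi_i^{-1}\partial_{\xi_i}$ and $\partial_{T_i}^*=\frac12\xi_i^2$ define an injective antihomomorphism $\widehat\calD\to\calA$ with $P\be=P^*\be$. Hence $(AP)\be=P^*(A\be)$ for $A,P\in\widehat\calD$. It follows that any $2^n+1$ of the series $\sum_m\eps^mF_{m\gamma}\be$ and $\sum_m\eps^m\tF_{m\gamma}\be$ are dependent over $\calA$. The $\calA$-module they generate thus has rank at most $2^n$, and it contains all the $F(\sigma\xi)$ and $\tF(\sigma\xi)$.
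\end{proof}

By a \emph{phase} we mean a series $\Psi=\sum T_i\Psi_i$ with $\Psi_i\in\Omega[\xi][[\eps]]$ and $\Psi_i=\frac12\xi_i^2+O(\eps)$.

\begin{lemma}\label{indep}
Consider finitely many series $u_{j}e^{\Psi^{(j)}}$, where the $\Psi^{(j)}$ are phases and $u_j\in\Omega[\xi][[\eps]]$. Suppose that, for each phase, the $u_j$ which accompany it are linearly independent over $\Omega(\xi)$. Then the series are linearly independent over $\Omega(\xi)[\partial_\xi]$.
\end{lemma}

\begin{proof}
Let $\mathbb F=\Omega(\xi)((\eps))$. A differential operator in $\xi$ takes $ue^\Psi$ to an element of $\mathbb F[T]e^\Psi$. The exponentials of distinct linear forms in $T$ are independent over $\mathbb F[T]$. So it suffices to treat a relation $\sum P_j(u_je^\Psi)=0$ with a single phase.

Let $r$ be the highest order of the $P_j$, and let $t_j(\xi,\zeta)$ be their symbols of order $r$. The terms of degree $r$ in $T$ give $\sum u_j\,t_j(\xi,\nabla_\xi\Psi)=0$. The linear map $T\mapsto\nabla_\xi\Psi$ is invertible over $\mathbb F$, because modulo $\eps$ its matrix is $\operatorname{diag}(\xi_i)$. Hence $\sum u_jt_j(\xi,\zeta)=0$ identically in $\zeta$. All the $t_j$ must then vanish, a contradiction.
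\end{proof}

\subsection{Recovering the even part}

Let $\sigma$ run over representatives of $\Gamma/\{\pm1\}$. The phases $\Phi(\sigma\xi)$ are then distinct. Indeed, for $i\ne l$ and $j$ large, the coefficient of $\xi_i^{2j+1}\xi_l$ in $c_j$ is nonzero by (\ref{cj}), since the corresponding $v_\beta$ is an indeterminate. Also $u\neq0$. By Lemma \ref{indep} the $2^n$ series
\begin{equation}\label{basis}
F^0(\sigma\xi),\qquad F^1(\sigma\xi)
\end{equation}
are independent over $\Omega(\xi)[\partial_\xi]$.

Apply Lemma \ref{dep} to the even and odd parts of the $F(\sigma\xi)$, together with the even part of $\tF$. Take the component of lowest weight in the resulting relation, with $\eps$ of weight $2$. This is a nontrivial relation, with differential operators as coefficients, between the series (\ref{basis}) and $\tF^0=e^{\widetilde\Phi}$. By Lemma \ref{indep}, $\widetilde\Phi$ is one of the $\Phi(\sigma\xi)$. After composing $\tV$ with a sign change we may assume that
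\[
\widetilde\Phi=\Phi .
\]

We claim that $\tV_{2j}=V_{2j}$ for all $j$. Suppose that this is known in even degrees below $2j$, where $j\geq2$. By (N2), (N3) and the part of (\ref{same}) which is free of $\eps$, we have $\langle\tV_{2j}\rangle=\langle V_{2j}\rangle$. So the coefficients which are not mixed agree. Then $\tilde c_{j-1}=c_{j-1}$ and (\ref{cj}) give
\[
\sum_{|\beta|=2j,\ \beta\text{ mixed}}(\tilde v_\beta-v_\beta)\,\ell_\beta(T)\,\xi^\beta=0,
\]
and the mixed coefficients agree too.

\subsection{Recovering the odd part}

Repeat the argument with the odd part of $\tF$. It shows that the series (\ref{basis}) and $\tF^1=\eps\tilde ue^\Phi$ are dependent. By Lemma \ref{indep}, the series $1$, $\eps u$, $\eps\tilde u$ are linearly dependent over $\Omega(\xi)$. Hence $\tilde u=tu$ with $t\in\Omega(\xi)$, that is,
\[
\tV_{2j+1}=t\,V_{2j+1}\qquad\text{for all }j .
\]
Thus $t$ is homogeneous of degree zero, and its denominator divides every $V_{2j+1}$. If $n\ge2$, two forms with independent indeterminate coefficients are coprime, so $t$ is a constant. If $n=1$ this follows from homogeneity alone.

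It remains to show that $t^2=1$. Let $V_d$ be the first nonzero term of odd degree, and let $\{H,f\}=V_d$. Under the substitution $V_{\rm odd}\mapsto tV_{\rm odd}$ the normal form is an even function of $t$, by (N1). It first depends on $t$ in degree $2d+2$, through the term $\frac12t^2\eps\langle[f,V_d]\rangle$. The eigenvalue of this term on $\phi_0$ is given by second order perturbation theory:
\[
-t^2h^{2d+2}\sum_{\alpha\ne0}\frac{(V_d(y)\phi_0,\phi_\alpha)^2}{|\alpha|}.
\]
The sum is a positive definite real quadratic form in the coefficients of $V_d$, so it is nonzero in $L$. By (\ref{same}), $t=\pm1$, and $\tV(x)=V(\pm x)$.

We have now established the following.

\begin{theorem}\label{univ}
If $V$ is the universal potential, and $\tV$ is a potential over an extension of $L$ with the same $a$ and with $\calE(\tV)=\calE(V)$, then $\tV=V\circ\sigma$ for some $\sigma\in\Gamma$.
\end{theorem}

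\section{Inverse spectral results in $n$ dimensions}\label{results}

\subsection{Spectral determinacy}

\begin{theorem}\label{main}
Let $n\ge1$, and let $X\subset J^k$ be an irreducible real algebraic set which is not contained in a resonant hyperplane. Then generic $V$ over $X$ is spectrally determined at the origin.
\end{theorem}

\begin{proof}
Let $D$ be as in Theorem \ref{rigid}. Introduce new indeterminates $\tilde v_\beta$, for all $\beta$ with $|\beta|\neq0,2$. Let $\mathfrak a\subset L[\tilde v]$ be the ideal generated by the coefficients of $\calE(\tV)-\calE(V)$, and put
\[
\rho=\prod_{\sigma\in\Gamma}\ \sum_{|\beta|\le D}(\tilde v_\beta-\sigma^\beta v_\beta)^2 .
\]
If $\mathfrak p\supset\mathfrak a$ is a prime ideal, Theorem \ref{univ}, applied to the field of fractions of $L[\tilde v]/\mathfrak p$, shows that $\rho\in\mathfrak p$. Hence some power of $\rho$ lies in $\mathfrak a$. This fact is expressed by a single identity. It involves finitely many elements of $L$, and only the $B_d$ and $\widetilde B_d$ with $d\le K$, say.

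For generic $V$ over $X$ the identity can be specialized, there is no resonance of order $\le2K$, and Theorem \ref{rigid} applies. Let $\tV$ be any admissible potential isospectral to such a $V$. By Lemma \ref{inv}, after an orthogonal change of variables it has the same constant and quadratic terms, and $\widetilde B_d=B_d$ for $d\le K$. So $\rho=0$. The coefficients are now real, so after a sign change $\tV$ and $V$ have the same $D$-jet. By Theorem \ref{rigid} they have the same Taylor series.
\end{proof}

\subsection{The size of the exceptional set}

\begin{corollary}\label{cor}
Let $n\ge1$.
\begin{enumerate}
\item[(a)] There is a nonzero polynomial in finitely many Taylor coefficients at the origin such that every admissible $V$ at which it does not vanish is spectrally determined at the origin. If such a $V$ is real analytic, then every real analytic admissible potential isospectral to it is of the form $V\circ O$, $O\in O(n)$.
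\item[(b)] Given any finite jet with nonresonant Hessian, a generic potential with that jet is spectrally determined at the origin.
\item[(c)] For every $c$ there are an integer $d$ and an algebraic set $Y\subset J^d$ of codimension at least $c$, such that every admissible $V$ of the form (\ref{taylor}) with nonresonant Hessian and $j^dV\notin Y$ is spectrally determined at the origin.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a) take $X=J^2$. The jets that can be rotated into the hypersurface $\Pi=0$ form a semialgebraic set of positive codimension in the space of all $d$-jets, since $J^d$ has codimension $\dim O(n)$ among jets without constant term. They therefore lie in the zero set of a nonzero polynomial. For (b) take $X$ to be a point.

Part (c) follows by an induction familiar from singularity theory \cite{Tou}. Given $Y$, discard those of its irreducible components which lie in a resonant hyperplane, and apply Theorem \ref{main} to each of the others. This replaces $Y$ by an algebraic set of larger codimension in a higher jet space.
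\end{proof}

\begin{remark}\label{sym}
If $V$ and $\tV$ are isospectral, both are even in each variable, and the Hessian is nonresonant, then Lemma \ref{inv} and (N2) show by induction that their Taylor series agree up to a permutation of the variables. This is the $n$-dimensional form of the theorem of \cite{GUW1} quoted in the introduction. The work in \S\S\ref{var}--\ref{fiber} is needed for the mixed coefficients, which do not appear in (N2) at their own degree.
\end{remark}

\section{The case of a potential well}\label{schr}

Now consider the operator $-\frac{\h^2}2\Delta+V$ on $\bbR^n$. We call $V$ a \emph{well} if it is smooth, has a unique global minimum $V(0)=0$, which is nondegenerate, and satisfies $\liminf_{|x|\to\infty}V>0$. Isospectrality is defined as before, using the eigenvalues at the bottom of the spectrum.

\begin{theorem}\label{well}
For every $n\ge1$ there is a nonzero polynomial in finitely many Taylor coefficients of order $\ge2$ with the following property. If it does not vanish at the well $V$, then every well isospectral to $V$ has the same Taylor series at $0$ as $V\circ O$, for some $O\in O(n)$. In particular, generic analytic wells are spectrally determined, up to $O(n)$, among all analytic wells.
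\end{theorem}

We prove this by checking each of the ingredients used above.

\subsection{The normal form and the eigenvalues}

After a rotation and a dilation of each variable, the symbol is $H_\omega+\sum_{|\beta|\ge3}v_\beta x^\beta$, with $H_\omega=\sum\omega_iI_i$ and $\omega_i>0$. The frequencies $\omega$ take the place of $a$. A resonance is now any relation $\omega\cdot\nu=0$ with $0\ne\nu\in\bbZ^n$, and $L=\bbR(\omega,v)$. A single conjugation $\Theta=e^{\ad q}$, with $q$ beginning in degree three and $\langle q\rangle=0$, takes the symbol to a torus invariant $B$. We put $E_\alpha=\sum h^dB_d[\alpha]$ and $\calE=\calG B$. Properties (N1) and (N2) hold, and
\begin{equation}\label{qb}
q_d=\sum_{|\beta|=d}v_\beta q^\beta+\text{terms depending on lower coefficients},
\end{equation}
where $\{H_\omega,q^\beta\}=x^\beta-\langle x^\beta\rangle$ and $\langle q^\beta\rangle=0$.

By the harmonic approximation \cite{Sim}, \cite{HS}, the numbers $\lambda_j/\h$ converge to the numbers $\sum\omega_i(\alpha_i+\frac12)$ arranged in increasing order. This replaces the min-max argument in Lemma \ref{quasi}, which now holds with error $O(h^{D+1})$ for the eigenvalues below any fixed multiple of $\h$. It also determines the $\omega_i$, through the identity $\sum_\alpha e^{-t\omega\cdot\alpha}=\prod(1-e^{-t\omega_i})^{-1}$.

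For the second half of Lemma \ref{inv}, let $d\le K$ and write
\[
\widetilde B_d[\alpha]-B_d[\alpha]=\sum_{|\gamma|\le d/2}b_\gamma\binom\alpha\gamma .
\]
Adding the eigenvalues in a cluster shows that the sum of this polynomial over each set $\{\alpha\in\bbN^n:\omega\cdot\alpha=E\}$ is zero. If some $b_\gamma\neq0$, take the one with $\omega\cdot\gamma$ least. It is unique, as there is no resonance of order $\le d$. For $E=\omega\cdot\gamma$ the sum equals $b_\gamma$, a contradiction.

Lemma \ref{sep}, Proposition \ref{hf}, (\ref{degwt}) and (\ref{far}) hold with the same proofs.

\subsection{The leading terms}

Give $\eps$ the weight $3$. By the first paragraph of the appendix, the terms of $\ad(\eps^lf)$, for $f(x,p)$ of degree $d$, have weights $3l+d-j-2$ with $2j+1\le d$. Hence $\ad q=\eps C+Z$, where $C=-\frac14q_3(-\partial_p,\partial_x)$. The operator $Z$ has positive weight, and finitely many terms of each weight.

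The operator $M(t)=e^{t\ad q}e^{-t\eps C}$ satisfies $M'=Me^{t\eps C}Ze^{-t\eps C}$, and commutation with $C$ lowers the degree of polynomial coefficients. So $M(1)-1$ also has positive weight and finitely many terms of each weight. Therefore
\begin{equation}\label{wellF}
F=\be\,e^{\eps c(\xi)}\Bigl(1+\sum_{r\ge1}f_r\Bigr),\qquad c(\xi)=-\tfrac14q_3(0,\xi),
\end{equation}
where $f_r$ is a \emph{polynomial} in $\xi,T,\eps$, homogeneous of weight $r$. This gives (\ref{crude}).

By (\ref{qb}) and (\ref{top}), for $m=\lfloor(|\beta|-1)/2\rfloor$ the component of weight $|\beta|-2-4m$ of $\partial F_m/\partial v_\beta$ is $\ell_\beta\xi^\beta\be$, where
\[
\ell_\beta\xi^\beta=\bigl(-\tfrac14\bigr)^m\times
\begin{cases}
q^\beta(0,\xi),&|\beta|\text{ odd},\\[2pt]
\sum T_i\xi_i\,\partial_{x_i}q^\beta(0,\xi),&|\beta|\text{ even}.
\end{cases}
\]
For mixed $\beta$ this is nonzero over $L$. To see it, put $\omega=(1,\dots,1)+\tau a$, with $a$ nonresonant, and let $\tau\to0$. If $|\beta|$ is odd, $q^\beta$ tends to the solution of $\{H,f\}=x^\beta$. If $|\beta|$ is even, $\tau q^\beta$ tends to the solution of $\{Q,f\}=(x^\beta)^{\av}$. In both cases the limit of the expression above is shown to be nonzero in the appendix.

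Thus (\ref{near}) holds, and Lemma \ref{cert}, Theorem \ref{rigid} and Lemma \ref{dep} follow as before.

\subsection{The end of the proof}

We need the analogue of Theorem \ref{univ}. Note first that a nonzero differential operator in $\xi$ is injective on $\Omega[\xi^{\pm1},T]\be$, as one sees from the terms of top degree in $T$. So $\wt(Pf)=\wt P+\wt f$ for $P\in\calA$ and $f\in\widehat\calP$.

Lemma \ref{dep} gives a nontrivial relation
\[
P\tF=\sum_{\sigma\in\Gamma}P_\sigma\bigl(F(\sigma\xi)\bigr),\qquad P,P_\sigma\in\calA .
\]
By (\ref{wellF}), each homogeneous component of it is a relation between the exponentials $e^{\eps\tilde c}$ and $e^{\eps c(\sigma\xi)}$, with coefficients polynomial in $\eps$. Hence the terms with a given exponential cancel among themselves. Since $c=\sum_{|\beta|=3}v_\beta\ell_\beta\xi^\beta$, the $2^n$ cubics $c(\sigma\xi)$ are distinct. It follows that, after a sign change in $\tV$,
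\[
\tilde c=c,\qquad P\tF=P_1F,\qquad P\ne0 .
\]
In particular $\tV_3=V_3$.

Suppose that $\tV$ and $V$ first differ in degree $d\ge4$. By (N2) they differ there only in mixed coefficients. We have
\[
P(\tF_m-F_m)=(P_1-P)F_m\qquad\text{for all }m .
\]
For $m=0$, (\ref{degwt}) gives $\wt(\tF_0-F_0)\ge d-2$, and so $\wt(P_1-P)\ge\wt P+d-2$. By (\ref{crude}) it follows that
\[
\wt(\tF_m-F_m)\ge d-2-3m\qquad\text{for all }m .
\]
But for $m=\lfloor(d-1)/2\rfloor\geq1$ the difference $\tF_m-F_m$ contains the nonzero term $\sum_{|\beta|=d}(\tilde v_\beta-v_\beta)\ell_\beta\xi^\beta\be$, of weight $d-2-4m$. This contradiction shows that $\tV=V$.

The proof of Theorem \ref{main} now applies without change. Undoing the dilation and the rotation takes the exceptional hypersurface to a semialgebraic set of positive codimension, which lies in the zero set of a nonzero polynomial. Theorem \ref{well} follows. \qed

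\appendix

\section{Proof of Proposition \ref{lead}}

\subsection{The operators of lowest weight}

Let $x$ and $p$ have weight $1$, and their derivatives weight $-1$. As in \S\ref{var}, an operator of weight $r$, applied to $e^{\xi\cdot x}$ and followed by $\calG$, gives an element of $\calP$ of weight $r$. Let $f(x,p)$ be homogeneous of degree $d$. The $j$th term of $\ad f$ in (\ref{moyal}) vanishes unless $2j+1\le d$, and is $\eps^j$ times an operator of weight $d-4j-2$. By Taylor's formula the last term is
\begin{equation}\label{top}
\begin{aligned}
&(-\eps/4)^j\,f(-\partial_p,\partial_x)&&\text{if }d=2j+1,\\
&(-\eps/4)^j\,(x,p)\cdot(\nabla f)(-\partial_p,\partial_x)&&\text{if }d=2j+2 .
\end{aligned}
\end{equation}

Now give $\eps$ the weight $2$. The terms of $\ad(\eps^lf)$ have weights $2l+d-2j-2$. For $\ad\eps g$ we have $l\ge1$, so the weight is at least $1$, with equality only when $l=1$ and $d=2j+1$. For $\ad q$ the degree $d$ is even, because $q$ commutes with $H$. So the weight is even and nonnegative, and it is zero only when $l=0$ and $d=2j+2$. Writing $g^0$ and $q^0$ for $g$ and $q$ at $\eps=0$, we obtain
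\[
\Theta e^{\xi\cdot x}=(1+\eps u)\,e^Ye^{\xi\cdot x}+\text{terms of weight}\ge2,
\]
where
\[
u=\sum_{j\ge0}(-\eps/4)^jg^0_{2j+1}(0,\xi),\qquad
Y=\sum_{j\ge1}(-\eps/4)^j(x,p)\cdot(\nabla q^0_{2j+2})(-\partial_p,\partial_x).
\]
The assertion about parity holds because $T$ and $\eps$ have even weights.

\subsection{The series $u$}

For odd $d$ the polynomial $g^0_d$ is odd and satisfies $\{H,g^0_d\}=V_d$. The flow of $H$ takes $(0,\xi)$ to $(\xi\sin t,\xi\cos t)$. Integrating over half a period gives
\[
g^0_d(0,\xi)=-\tfrac12V_d(\xi)\int_0^\pi\sin^dt\,dt .
\]
This is the stated formula for $u$, with $\kappa_j\ne0$.

\subsection{The phase}

The operator $Y$ has the form $w\cdot\eta(\partial_w)$, where $w=(x,p)$. Therefore $e^{tY}e^{\zeta(0)\cdot w}=e^{\zeta(t)\cdot w}$, where $\dot\zeta=\eta(\zeta)$. Let $(\zeta',\zeta'')$ be the value at $t=1$ of the solution starting at $(\xi,0)$. Then $F^0=e^\Phi$ with
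\[
\Phi=\tfrac12\sum T_i\bigl(\zeta_i'^2+\zeta_i''^2\bigr),
\]
which is linear in $T$. Its coefficient of $\eps^j$ is
\[
c_j=\bigl(-\tfrac14\bigr)^j\sum T_i\xi_i\,\partial_{x_i}q^0_{2j+2}(0,\xi)+\text{terms depending only on }q^0_4,\dots,q^0_{2j}.
\]

By (N3), a coefficient $v_\beta$ with $|\beta|=2j+2$ enters $q^0_{2j+2}$ as $v_\beta f$, where $\{Q,f\}=(x^\beta)^{\av}-\langle x^\beta\rangle$ and $\langle f\rangle=0$. The polynomial $f$ is homogeneous of degree $\beta_i$ in $(x_i,p_i)$ for each $i$. Hence
\[
\bigl(-\tfrac14\bigr)^j\sum T_i\xi_i\,\partial_{x_i}f(0,\xi)=\ell_\beta(T)\,\xi^\beta
\]
for a linear form $\ell_\beta$, which proves (\ref{cj}). At $T=a$ the sum on the left is $\{Q,f\}(0,\xi)$. If $\beta$ is mixed, this equals $(x^\beta)^{\av}(0,\xi)$, and so
\[
\ell_\beta(a)=\bigl(-\tfrac14\bigr)^j\frac1{2\pi}\int_0^{2\pi}\sin^{2j+2}t\,dt\ne0 .
\]
This completes the proof. \qed

\end{document}
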